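\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\def\bbg{\mathbb{G}}
\def\bbp{\mathbb{P}}
\def\bbm{\mathbb{M}}
\def\bbl{\mathbb{L}}
\def\bbu{\mathbb{U}}
\def\bbf{\mathbb{F}}
\def\ocal{\mathcal{O}}
\def\vcal{\mathcal{V}}
\def\lcal{\mathcal{L}}
\def\hcal{\mathcal{H}}
\def\gfr{\mathfrak{g}}
\def\afr{\mathfrak{a}}
\def\cfr{\mathfrak{c}}
\def\vol{{\rm vol}}
\def\SL{{\rm SL}}
\def\End{{\rm End}}
\def\ad{{\rm ad}}
\def\ab{{\rm ab}}
\def\cdim{{\rm codim}}

\title{The number of generators of a lattice\\ in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a simply connected simple group of rank at least 2 over a local field of characteristic $p\ge5$, not of type A. We prove that the largest number of generators needed by a lattice of covolume at most $x$ in $G$ lies between two constant multiples of $\log x$. This establishes for these groups, with the optimal rate, the analogue of a conjecture of Ab\'ert, Gelander and Nikolov. In type A we prove the same upper bound for the non-uniform lattices outside one family.

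We also show that each of these lattices has a subgroup of finite index whose number of generators is bounded in terms of $\dim G$ alone.
\end{abstract}

\section{Introduction and statement of results.}

Let $G$ be a simple group of higher rank over a local field, with a fixed Haar measure. Write $d(\Gamma)$ for the least number of generators of a group $\Gamma$, and put
\[
d_x(G):=\sup\{d(\Gamma)\mid \Gamma\text{ is a lattice in }G,\ \vol(G/\Gamma)\le x\}.
\]
Ab\'ert, Gelander and Nikolov~\cite{AGN} conjectured that $d_x(G)=o(x)$ for real groups. Beyond this conjecture lies the problem of finding the true rate of growth of $d_x(G)$. As far as we know, this rate has not been determined for any higher rank simple group. We determine it for all groups not of type A in characteristic at least 5.

\begin{thm}\label{t:main}
Let $K$ be a local field of characteristic $p\ge5$. Let $\bbg_0$ be a simply connected, absolutely almost simple $K$-group of $K$-rank at least $2$, and let $G=\bbg_0(K)$. If $\bbg_0$ is not of type {\rm A}, then there are $C_1,C_2>0$, depending only on $G$, such that
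\[
C_1\log x\le d_x(G)\le C_2\log x
\]
for all large $x$.
\end{thm}

\noindent
Most of the earlier work concerns real groups. Gelander~\cite{Ge} proved that $d_x(G)=O(x)$. Fr\k{a}czyk, Mellick and Wilkens~\cite{FMW} proved the conjecture for torsion-free lattices, and Slutsky~\cite{Sl} recently proved it in general. Slutsky's quantitative bound saves a power of the injectivity radius, which is at most logarithmic in the covolume. For non-uniform real lattices, Lubotzky and Slutsky~\cite{LSl} obtained $d(\Gamma)=O(\log\vol(G/\Gamma))$, and a sharper bound for most $G$.
\\

\noindent
Less was known in positive characteristic. A sublinear bound for torsion-free uniform lattices on affine buildings is proved in~\cite{Sl}, but the groups of Theorem~\ref{t:main} have no uniform lattices. The lower bound in Theorem~\ref{t:main} is known~\cite[Section 4]{LSl}, and the new part is the upper bound. The proof in~\cite{LSl} rests on two facts that fail in characteristic $p$. The first is that the closed subgroups of a compact $p$-adic group need only boundedly many generators. The second is that unipotent arithmetic groups are finitely generated.
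\\

\noindent
We replace the first fact by the key idea of Salehi Golsefidy's work on counting lattices~\cite{SG}, which builds on~\cite{LSh,ANS}. A subalgebra of finite codimension in the graded Lie algebra of a product of parahoric subgroups is nearly perfect, with constants that do not depend on the number of factors. In~\cite{SG} this is used to count subgroups. Here it bounds the number of generators of a profinite completion.

The method also covers most non-uniform lattices in type A. Every lattice in $G$ comes from a group over a global function field $k$, and so has a $k$-rank. We call the lattice \emph{exceptional} if its $k$-rank is one and $G\simeq\SL_3(D)$ for a central division algebra $D$ over $K$ (possibly $D=K$).

\begin{thm}\label{t:nonuniform}
Let $G$ be as in Theorem~\ref{t:main}, but allow type {\rm A}. Normalize the Haar measure so that all covolumes are at least $2$. There is $C=C(G)$ such that every non-uniform, non-exceptional lattice $\Gamma$ in $G$ satisfies
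\[
d(\Gamma)\le C\log\vol(G/\Gamma)\qquad\text{and}\qquad|\Gamma^{\ab}|\le\vol(G/\Gamma)^C.
\]
\end{thm}

\noindent
To pass from the profinite completion to $\Gamma$ itself we need a substitute for the second fact. For non-uniform higher rank real lattices, Sharma and Venkataramana~\cite{SV} found subgroups of finite index with three generators, and Meiri~\cite{Me} showed that two suffice in $\SL_m(\mathbb Z)$, $m\ge3$. We prove a positive characteristic version, with a larger constant.

\begin{thm}\label{t:virtual}
Every lattice as in Theorem~\ref{t:nonuniform} has a subgroup of finite index generated by at most $2(\dim\bbg_0)^3$ elements.
\end{thm}

\begin{cor}\label{c:profinite}
For such a lattice, $d(\widehat\Gamma)\le d(\Gamma)\le d(\widehat\Gamma)+2(\dim\bbg_0)^3$, where $\widehat\Gamma$ is the profinite completion of $\Gamma$.
\end{cor}

\noindent
We prove nothing in characteristic 2 or 3, and two kinds of lattices in type A are left open.

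\begin{question}
Does the bound on $d(\Gamma)$ in Theorem~\ref{t:nonuniform} hold for the exceptional lattices, and for the uniform ones?
\end{question}

\begin{question}
For $G$ as in Theorem~\ref{t:main}, does $d_x(G)/\log x$ converge?
\end{question}

\noindent
Theorem~\ref{t:virtual} will follow from a result on parabolic subgroups, which we state in the notation of Section~\ref{ss:notation}. The group $\bbu(J)$ in it is infinite and locally finite. We show that it nevertheless lies in a subgroup with few generators, however deep the level $J_0$ is.

\begin{thm}\label{t:parabolic}
Assume that $\bbg(\ocal)$ is a non-uniform, non-exceptional lattice in $G$. Let $\bbp$ be a maximal proper parabolic $k$-subgroup of $\bbg$, with unipotent radical $\bbu$. For every nonzero ideal $J_0$ of $\ocal$ there is a subgroup of $\bbp(J_0)$, generated by at most $2(\dim\bbg)^2$ elements, which contains $\bbu(J)$ for some nonzero ideal $J$.
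\end{thm}

\subsection{Outline of the argument}
The general scheme is that of~\cite{LSl}: we bound $d(\widehat\Gamma)$ and $d(\Gamma)-d(\widehat\Gamma)$ separately. Let $\Gamma$ have covolume $x$. In Section~\ref{s:profinite} we estimate $d(\widehat\Gamma)$ in three steps.
\begin{itemize}
\item[1-] We show that the closure of a large subgroup of $\Gamma$ contains a hyperspecial parahoric subgroup at every place outside a set $T$ of degree $O(\log x)$.
\item[2-] We generate the product of these hyperspecial subgroups by few elements.
\item[3-] We treat all the places in $T$ at once, by the graded Lie algebra inequality of~\cite{SG}.
\end{itemize}
In Section~\ref{s:virtual} we prove Theorem~\ref{t:parabolic}. A Levi subgroup of $\bbp$ acts on an $\ocal$-lattice $\vcal$ in the abelianization of $\bbu$.
\begin{itemize}
\item[1-] Using a trace identity of Razmyslov, we choose a few elements of the Levi subgroup whose group ring contains a central element $z$ such that $\vcal$ is finitely generated over $\bbf_p[z]$. The rank of this module is not under control.
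\item[2-] We choose a few more elements, which look like root elements modulo a suitable $f(z)$. Their logarithms and Lie brackets produce all the scalars modulo $f(z)$. By Nakayama's lemma, a few vectors then generate a submodule of finite index in $\vcal$.
\item[3-] We reach the deeper layers of $\bbu$ by commutators.
\end{itemize}
A theorem of Raghunathan and Venkataramana on unipotent generators then gives Theorem~\ref{t:virtual}.

\section{Notation, conventions and preliminaries.}

\subsection{Fields and groups.}\label{ss:notation}
Throughout, $G=\bbg_0(K)$ is as in Theorem~\ref{t:nonuniform} and $n=\dim\bbg_0$. Logarithms of real numbers are to base 2. The constants implied by $\ll$ depend only on $G$. In a profinite group, generators and commutator subgroups are meant topologically.

The letter $k$ denotes a global function field of genus $g_k$, with a place $v$ such that $k_v=K$. We write $\ocal$ for the ring of functions regular away from $v$. For a place $w$, let $\ocal_w$ be the valuation ring of $k_w$, and let $\bbf_w$ be its residue field, of order $q_w$. For a finite set $T$ of places, put $\|T\|=\prod_{w\in T}q_w$. An \emph{$\ocal$-lattice} in a $k$-vector space is a finitely generated $\ocal$-submodule that spans it.

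We write $\bbg\subseteq\SL_m$ for a $k$-group that becomes isomorphic to $\bbg_0$ over $K$. For a $k$-subgroup $\mathbb H$ of $\bbg$ and a nonzero ideal $J$ of $\ocal$, let $\mathbb H(J)$ be the group of those $h\in\mathbb H(k)\cap\SL_m(\ocal)$ with $h\equiv1\pmod J$.

\subsection{Arithmetic groups.}
By the arithmeticity theorem~\cite{Mar}, every lattice in $G$ is commensurable with a group $\bbg(\ocal)$. It is non-uniform exactly when $\bbg$ is $k$-isotropic~\cite{Ha69}. By Harder's theorem~\cite{Ha75}, an anisotropic absolutely almost simple group over a global function field has type A. So outside type A every lattice is non-uniform and non-exceptional.

We use strong approximation~\cite{Pr} in the following form. If $\bbl$ is simply connected and semisimple, and all its $k$-simple factors are $K$-isotropic, then $\bbl(k)$ is dense in the adelic points of $\bbl$ away from $v$. We need two more results.

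\begin{thm}\label{t:known}
Assume that $\bbg$ is $k$-isotropic.
\begin{itemize}
\item[1-] {\rm(\cite{Ra76,Ra86}; see \cite[Theorems 2 and 3]{PR}.)} Every subgroup of finite index in $\bbg(\ocal)$ contains some $\bbg(J)$.
\item[2-] {\rm(\cite{Ra92,Ve}.)} Let $\bbu^{\pm}$ be the unipotent radicals of two opposite minimal parabolic $k$-subgroups. For every nonzero ideal $J$, the groups $\bbu^+(J)$ and $\bbu^-(J)$ generate a subgroup of finite index in $\bbg(\ocal)$.
\end{itemize}
\end{thm}

\subsection{Covolumes and graded Lie algebras.}
We quote two results of~\cite{SG}, with the numbering of the arXiv version. The first is stated there under Weil's conjecture on Tamagawa numbers, which has since been proved by Gaitsgory and Lurie~\cite{GL}.

\begin{thm}[{\cite[Section 4.1, Theorem 21, Lemma 34]{SG}}]\label{t:covolume}
The covolumes of the lattices in $G$ are bounded away from zero. Let $\Gamma_0$ be a maximal lattice of covolume at most $x$, where $x\ge2$. Then there are $k$, $\bbg$ and a coherent family of parahoric subgroups $P_w\subseteq\bbg(k_w)$, $w\ne v$, such that $\Lambda=\bbg(k)\cap\prod_{w\ne v}P_w$ lies in $\Gamma_0$ and
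\[
\log[\Gamma_0:\Lambda]+g_k+\log\|T_0\|\ll\log x.
\]
Here $T_0$ is the set of places $w\neq v$ at which $P_w$ is not hyperspecial.
\end{thm}

\noindent
From now on all covolumes are at least 2. In particular, every lattice lies in a maximal one.

Let $P_w^{(i)}$, $i\ge1$, be the congruence filtration of $P_w$. The group $P_w^{(1)}$ is pro-$p$, and $\log[P_w:P_w^{(1)}]\ll\log q_w$. For a finite set $T$ of places, let $\lcal_T$ be the graded Lie algebra over $\bbf_p$ of the filtration $\prod_{w\in T}P_w^{(i)}$.

\begin{thm}[{\cite[Proposition 36]{SG}}]\label{t:graded}
Every $\bbf_p$-subalgebra $\hcal$ of finite codimension in $\lcal_T$ satisfies
\[
\cdim_{\hcal}[\hcal,\hcal]\ll\log\|T\|+\cdim_{\lcal_T}\hcal.
\]
\end{thm}

\section{Generators of the profinite completion.}\label{s:profinite}
In this section $x$, $k$, $P_w$ and $T_0$ are as in Theorem~\ref{t:covolume}, and $P=\prod_{w\ne v}P_w$.

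\subsection{Hyperspecial parahoric subgroups.}

\begin{lem}\label{l:hyperspecial}
Let $w\notin T_0\cup\{v\}$. Then $P_w$ is perfect and $d(P_w)\le n+2$. Moreover $P_w$ has a unique maximal open normal subgroup. The corresponding quotient $S_w$ is a non-abelian simple group with $|S_w|\ge q_w$.
\end{lem}
\begin{proof}
The group $Q=P_w/P_w^{(1)}$ consists of the $\bbf_w$-points of a simply connected absolutely almost simple group. Since $p\ge5$, it is quasi-simple and has two generators~\cite{St62}. Each $P_w^{(i)}/P_w^{(i+1)}$ is identified with its Lie algebra $\gfr$, and commutators induce the bracket. As $\gfr$ is perfect, $[P_w^{(1)},P_w^{(1)}]=P_w^{(2)}$. So any subset of $P_w^{(1)}$ that generates it modulo $P_w^{(2)}$ generates it.

Let $e\in\gfr$ be a vector of the highest root, and let $I\subseteq\End(\gfr)$ be the image of the augmentation ideal of $\bbf_p[Q]$. For $r\in\bbf_w$, the corresponding root element acts by $\exp(r\,\ad\,e)$, and $(\ad\,e)^3=0$. Taking logarithms shows that $I$ contains $\bbf_w\,\ad\,e'$ for every $Q$-conjugate $e'$ of $e$.

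The quotient of $\gfr$ by its center is an irreducible module with restricted highest weight, so it remains irreducible under $Q$~\cite[\S13]{St68}. Hence the vectors $e'$ span $\gfr$ over $\bbf_w$ modulo its center. If $y_1,\dots,y_n$ is an $\bbf_w$-basis of $\gfr$, it follows that
\[
\sum_jIy_j\supseteq\sum_{e'}[e',\gfr]=[\gfr,\gfr]=\gfr.
\]
Thus the $\bbf_p[Q]$-module $\gfr$ has $n$ generators and no nonzero trivial quotient. This gives $d(P_w)\le n+2$, and shows that $P_w$ is perfect.

Every finite simple quotient of $P_w$ is therefore non-abelian. It kills the prosolvable normal subgroup lying over the center of $Q$. So it equals $S_w=Q/Z(Q)$, which contains a root group of order $q_w$.
\end{proof}

\begin{lem}\label{l:product}
For every finite set $T\supseteq T_0$, we have $d\big(\prod_{w\notin T\cup\{v\}}P_w\big)\ll1+\log(g_k+1)$.
\end{lem}
\begin{proof}
By Weil's bound, $k$ has at most $4(g_k+1)Y$ places with $q_w\le Y$. So for a given $w$, at most $4(g_k+1)|S_w|$ places $w'$ have $S_{w'}\simeq S_w$. Let $s$ be the least integer with $2^{s-1}>4(g_k+1)$.

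Enumerate the places outside $T\cup\{v\}$. For each $w$ in turn we choose a tuple in $P_w^{\,n+2+s}$ whose first $n+2$ entries generate $P_w$. We require that no isomorphism $S_{w'}\to S_w$, with $w'$ earlier, carries the image of one tuple to the image of the other. Such an isomorphism is determined by the first $n+2$ entries. So each $w'$ forbids at most one of the $|S_w|^s$ possible images of the last $s$ entries, and a choice exists.

These tuples give $n+2+s$ elements of the product. Let $H$ be the closed subgroup that they generate. By Goursat's lemma and Lemma~\ref{l:hyperspecial}, $H$ maps onto $P_w\times P_{w'}$ whenever $w\neq w'$. A subgroup of a finite product of perfect groups that maps onto every pair of factors is the whole product~\cite[Lemma 5.2.2]{Ri}. Applying this to finite quotients, we see that $H$ is everything.
\end{proof}

\subsection{Open subgroups.}
The next lemma is proved as in~\cite[Section 5.1]{SG}.

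\begin{lem}\label{l:level}
Let $H$ be an open subgroup of index at most $x$ in $P$, and put $T=T_0\cup\{w\mid P_w\not\subseteq H\}$. Then $\log\|T\|\ll\log x$.
\end{lem}
\begin{proof}
By the theorem of Babai, Cameron and P\'alfy, $H$ contains an open subnormal subgroup $N$ of $P$ with $\log[P:N]\ll\log x$; see \cite[Proposition 4.3]{Lu} and \cite[Section 5.1]{SG}. Write $N=N_r\lhd\dots\lhd N_0=P$.

Let $w\notin T_0$, and suppose that $N$ has nontrivial image in $S_w$. The image is subnormal, so it is all of $S_w$. If $P_w\subseteq N_i$, then $[P_w,N_{i+1}]$ is a normal subgroup of $P_w$ that lies in $N_{i+1}$ and maps onto $S_w$. By Lemma~\ref{l:hyperspecial} it equals $P_w$. By induction, $P_w\subseteq N$.

Hence $N$ has trivial image in $S_w$ for every $w\in T\setminus T_0$, and so $[P:N]\ge\|T\setminus T_0\|$. Theorem~\ref{t:covolume} bounds $\|T_0\|$.
\end{proof}

\begin{prop}\label{p:open}
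Every open subgroup $H$ of index at most $x$ in $P$ satisfies
\[
d(H)+\log|H^{\ab}|\ll\log x.
\]
\end{prop}
\begin{proof}
Take $T$ as in Lemma~\ref{l:level}. Then $H=H_T\times\prod_{w\notin T\cup\{v\}}P_w$, with $H_T\subseteq\prod_{w\in T}P_w$. The second factor is perfect. By Lemma~\ref{l:product} and Theorem~\ref{t:covolume}, its number of generators is $\ll\log x$.

Put $H_1=H_T\cap\prod_{w\in T}P_w^{(1)}$. Then $\log[H_T:H_1]\ll\log\|T\|\ll\log x$, so it suffices to treat $H_1$. Let $\hcal\subseteq\lcal_T$ be its associated graded subalgebra. This has codimension at most $\log x$, and the graded subalgebra associated with $[H_1,H_1]$ contains $[\hcal,\hcal]$. Since $H_1$ is a pro-$p$ group, Theorem~\ref{t:graded} gives
\[
d(H_1)\le\log_p|H_1^{\ab}|\le\cdim_{\hcal}[\hcal,\hcal]\ll\log\|T\|+\log x\ll\log x.\qedhere
\]
\end{proof}

\section{Subgroups of finite index with few generators.}\label{s:virtual}
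In Sections~\ref{ss:radical}--\ref{ss:higher} we keep the hypotheses of Theorem~\ref{t:parabolic}. We fix a Levi $k$-subgroup $\bbm$ of $\bbp$ and write $\bbm'$ for its derived group, which is simply connected.

\subsection{Layers of the unipotent radical.}\label{ss:radical}
The parabolic subgroup $\bbp$ corresponds to a Galois orbit $\Omega$ of simple roots, and $|\Omega|\le3$. The \emph{level} of a root is the sum of its coefficients at the members of $\Omega$. Let $\bbu_i$ be generated by the root groups of level at least $i$, and let $V_i$ be the level $i$ part of the Lie algebra of $\bbg$. Put $V=V_1$. Since $p\ge5$, the following hold by~\cite{ABS} and Galois descent.
\begin{itemize}
\item[1-] There are $\bbm$-equivariant surjective $k$-homomorphisms $\pi_i:\bbu_i\to V_i$ with kernel $\bbu_{i+1}$. Commutators induce the Lie bracket, and $[V_1,V_i]$ spans $V_{i+1}$.
\item[2-] Over the separable closure $k_s$ we have $V=\bigoplus_{\alpha\in\Omega}V^\alpha$. Here $V^\alpha$ is an absolutely irreducible $\bbm$-module that has $\alpha$ as a weight. The Galois group permutes these summands transitively.
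\end{itemize}
Each $\pi_i$ has a section, as a morphism of $k$-varieties, that sends $0$ to $1$. Clearing denominators in $\pi_i$ and in this section gives one more fact.
\begin{itemize}
\item[3-] For every $J\ne0$, the group $\pi_i(\bbu_i(J))$ lies between two $\ocal$-lattices. It lies in any prescribed $\ocal$-lattice if $J$ is small enough.
\end{itemize}

\noindent
The next lemma is the only place where we use that the lattice is not exceptional.

\begin{lem}\label{l:unbounded}
For every $\alpha\in\Omega$, the group $\bbm'(K)$ acts on $V^\alpha\otimes\overline K$ with unbounded image.
\end{lem}
\begin{proof}
Let $E$ be $k$ or $K$. Suppose that $\bbg$ has $E$-rank at least 2 and that $\Omega$ is a single orbit under the Galois group of $E$. Then all members of $\Omega$ restrict to one simple relative root $a$ over $E$. The relative Dynkin diagram is connected, so $a$ has a neighbor $b$. The coroot of $b$ is a cocharacter of $\bbm'$ defined over $E$, and it pairs nontrivially with every $\alpha\in\Omega$. This proves the lemma in that case.

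There remains the case where $\bbg$ has $k$-rank one and $\Omega$ breaks up over $K$. By Tits' tables~\cite[Table II]{Ti}, an index of rank one with $|\Omega|>1$ is one of the following.
\begin{itemize}
\item[1-] ${}^2{\rm E}_{6,1}^{29}$. Its anisotropic kernel has type ${\rm D}_4$, which Harder's theorem excludes.
\item[2-] ${}^2{\rm D}_{r,1}^{(r-1)}$ with $r\ge4$. This needs a division algebra of degree $r-1\ge3$ with an involution of the first kind, and there is none over a global field.
\item[3-] The index of ${\rm SU}(h)$, where $h$ is a hermitian form of Witt index one in $r\ge3$ variables over a division algebra with an involution of the second kind.
\end{itemize}
In the last case $\Omega$ breaks up over $K$ only if $\bbg$ becomes an inner form. Then $G=\SL_r(D)$ for a central simple $K$-algebra $D$, and
\[
\bbm'(K)=\SL_1(D)\times\SL_{r-2}(D)\times\SL_1(D).
\]
The two modules $V^\alpha$ are the two blocks just above the diagonal. The action on each of them is unbounded unless $r=3$ and $D$ is a division algebra. That is the exceptional case.
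\end{proof}

\noindent
Let $\bbl$ be the product of those $k$-simple factors of $\bbm'$ that are $K$-isotropic, and put $\Gamma_L=\bbl(J_0)$. The other factors have compact groups of $K$-points, so Lemma~\ref{l:unbounded} also holds for $\bbl(K)$. The group $\Gamma_L$ is a lattice in $\bbl(K)$. By strong approximation it is Zariski dense in $\bbl$.

Let $\vcal$ be the $\ocal$-span of $\pi_1(\bbu(J_0))$. It is a $\Gamma_L$-stable $\ocal$-lattice in $V$. For a subgroup $\Theta$ of $\Gamma_L$, let $R(\Theta)$ be the $\bbf_p$-span of its image in $\End(V)$. This is a ring, and it preserves $\vcal$.

\subsection{A central element of the group ring.}
Let $A$ be the $k$-span of the image of $\Gamma_L$ in $\End(V)$. As $\bbl$ is a direct factor of $\bbm'$, each $V^\alpha$ is a direct sum of copies of one irreducible $\bbl$-module $\tau_\alpha$. By Zariski density, $A\otimes k_s$ is the product of the algebras $\End(\tau)$, where $\tau$ runs over the distinct $\tau_\alpha$. The Galois group permutes these factors transitively. So $A$ is simple, and its center $F$ is a separable extension of $k$ of degree at most 3. Let $\chi:A\to F$ be the reduced trace.

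\begin{lem}\label{l:scalar}
There is a subgroup $\Theta_0\subseteq\Gamma_L$ with at most $n^2+3$ generators such that $R(\Theta_0)$ contains an element $z\in F$ with a pole at every place of $F$ above $v$.
\end{lem}
\begin{proof}
Let $u$ be a place of $F$ above $v$. By Lemma~\ref{l:unbounded}, the closure $C$ of the image of $\bbl(K)$ in $(A\otimes_FF_u)^\times$ is not compact. If the lattice $\Gamma_L$ mapped into a compact subgroup $C'$ of $C$, then $C/C'$ would carry a finite invariant measure, and $C$ would be compact. So $\Gamma_L$ is unbounded in $A\otimes_FF_u$. The form $\chi(ab)$ is nondegenerate and $\Gamma_L$ spans $A$. Hence there is $\theta_u\in\Gamma_L$ such that $\chi(\theta_u)$ has a pole at $u$.

Let $\Theta_0$ be generated by the $\theta_u$ and by at most $n^2$ elements that span $A$, and put $R=R(\Theta_0)$. Choose positive integers $j_u$, each much larger than the previous ones, and put
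\[
z_0=\sum_{u\mid v}\chi(\theta_u)^{2j_u}.
\]
At each place above $v$, the summands that have a pole have poles of different orders. So $z_0$ has a pole at every such place.

We now use Razmyslov's trace identity; see~\cite[Section 1.4]{Ro}. Put $t=\dim_FA$, and consider the Capelli polynomial
\[
c(x_1,\dots,x_t;y_1,\dots,y_{t-1})=\sum_{\sigma\in{\rm Sym}(t)}{\rm sgn}(\sigma)\,x_{\sigma(1)}y_1x_{\sigma(2)}\cdots y_{t-1}x_{\sigma(t)}.
\]
It is multilinear and does not vanish identically on $A$. So its values on $R$ generate a nonzero ideal $\cfr$ of $R$. It is alternating in $t$ variables from a $t$-dimensional space. So for every $F$-linear map $\varphi:A\to A$,
\[
\sum_ic(x_1,\dots,\varphi(x_i),\dots,x_t;y)={\rm tr}(\varphi)\,c(x_1,\dots,x_t;y).
\]
The map $a\mapsto\theta_ua\theta_u$ preserves $R$ and has trace $\chi(\theta_u)^2$. Therefore $\chi(\theta_u)^2\cfr\subseteq\cfr$ for every $u$, and hence $z_0\cfr\subseteq\cfr$.

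The ring $B=\bbf_p(z_0)R$ is finite dimensional over $\bbf_p(z_0)$. It is prime, because its $F$-span is the simple algebra $A$. Hence it is simple, and its nonzero ideal $\bbf_p(z_0)\cfr$ contains 1. Clearing denominators gives a nonzero polynomial $f_0$ over $\bbf_p$ with $f_0(z_0)\in\cfr$. Take $z=z_0f_0(z_0)$.
\end{proof}

\noindent
Fix $\Theta_0$ and $z$. Since $z$ preserves $\vcal$, it lies in the integral closure $\ocal_F$ of $\ocal$ in $F$. So its poles are exactly the places above $v$, and $\ocal_F$ is a finite $\bbf_p[z]$-module. It follows that
\begin{equation}\label{e:fg}
\vcal\text{ is a finitely generated $\bbf_p[z]$-module.}
\end{equation}
A submodule of finite index in $\vcal$ contains $h(z)\vcal$ for some nonzero polynomial $h$. Hence
\begin{equation}\label{e:lattice}
\text{every $\bbf_p[z]$-submodule of finite index in $\vcal$ contains an $\ocal$-lattice.}
\end{equation}

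\subsection{The first layer.}
Choose elements $u_j\in\bbu(J_0)$, $1\le j\le\dim V$, whose images $\xi_j=\pi_1(u_j)$ form a $k$-basis of $V$.

\begin{lem}\label{l:first}
One can adjoin at most $3n$ elements of $\Gamma_L$ to $\Theta_0$ so that, for the resulting group $\Theta$, the module $W=\sum_jR(\Theta)\xi_j$ has finite index in $\vcal$.
\end{lem}
\begin{proof}
We first make some choices. Take $r_1\in\ocal\setminus k^p$, and take $r_2\in\ocal$ that generates the separable extension $k/\bbf_p(r_1)$. Since $\ocal$ is integral over $\bbf_p[r_1]$, the subring $\bbf_p[r_1,r_2]$ has finite index in $\ocal$.

Let $k'/k$ be a finite Galois extension that contains $F$ and splits $\bbm$. Over $k'$, fix Chevalley root homomorphisms $x_\beta$ for the roots $\beta$ of $\bbl$. Let $e_\beta$ be the operator by which the corresponding root vector acts on $V\otimes k'$. Root strings have length at most 4 and $p\ge5$. So $e_\beta^4=0$, and $x_\beta(r)$ acts by $\exp(re_\beta)$. Also
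\begin{equation}\label{e:bracket}
[[re_\beta,e_{-\beta}],r'e_\beta]=2rr'e_\beta
\end{equation}
for all scalars $r,r'$.

We claim that $\sum_\beta e_\beta V^\alpha=V^\alpha$ for each $\alpha$. The $\beta$-root vectors generate the Lie algebra of $\bbl$, so the left side is an $\bbm$-submodule. It is nonzero: $\bbl$ acts nontrivially on $V^\alpha$ by Lemma~\ref{l:unbounded}, so some $e_\beta$ does. The claim follows by irreducibility.

There is therefore a finite set $\Sigma$ of places of $k$, containing $v$, such that every $w\notin\Sigma$ has the following properties.
\begin{itemize}
\item[1-] It is unramified in $k'$, and it is prime to $J_0$ and to the conductor of $\bbf_p[r_1,r_2]$ in $\ocal$.
\item[2-] The $\xi_j$ form a basis of $\vcal_w=\vcal\otimes\ocal_w$.
\item[3-] If $w$ splits completely in $k'$, then under any $k$-embedding $k'\to k_w$ we have $x_\beta(\ocal_w)\subseteq\SL_m(\ocal_w)$ and $\sum_\beta e_\beta\vcal_w=\vcal_w$.
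\end{itemize}

\noindent
Next we find an irreducible polynomial $f$ over $\bbf_p$ such that every place of $k$ dividing $\det f(z)$ lies outside $\Sigma$ and splits completely in $k'$. Here $f(z)$ is viewed as an endomorphism of $\vcal$.

Apply Chebotarev's theorem to the separable part of $k'/\bbf_p(z)$, and note that a purely inseparable extension does not change residue fields. We get $\varepsilon>0$ and arbitrarily large $\delta$ for which at least $\varepsilon p^\delta/\delta$ monic irreducible polynomials $f$ of degree $\delta$ have the following property: every zero of $f(z)$ in $k'$ has a residue field of order $p^\delta$.

Let $w\notin\Sigma$ lie below such a zero. Either $q_w=p^\delta$, and then $w$ splits completely in $k'$, or $q_w\le p^{\delta/2}$. The number of places that lie in $\Sigma$ or have $q_w\le p^{\delta/2}$ is at most a constant times $p^{\delta/2}$. Each of them rules out at most $[k':k]$ polynomials. So for large $\delta$ a suitable $f$ remains.

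Put $\afr=(\det f(z))\ocal$, so that $\afr\vcal\subseteq f(z)\vcal$. Fix a $k$-embedding $k'\to k_w$ for each $w\mid\afr$. Then each $e_\beta$ acts on $\vcal/\afr\vcal$. By strong approximation, $\Gamma_L$ is dense in $\prod_{w\mid\afr}(\bbl(k_w)\cap\SL_m(\ocal_w))$. So for each root $\beta$ and each $r\in\{1,r_1,r_2\}$ there is an element of $\Gamma_L$ that acts on $\vcal/\afr\vcal$ by $\exp(re_\beta)$. Adjoin these elements to $\Theta_0$ to form $\Theta$.

Let $\overline R$ be the image of $R(\Theta)$ in $\End(\vcal/\afr\vcal)$. The logarithm of $\exp(re_\beta)$ is a polynomial in it with coefficients in $\bbf_p$. So the additive group
\[
\{r\in\ocal/\afr\mid re_\beta\in\overline R\}
\]
contains $1$, $r_1$ and $r_2$. Since $e_{-\beta}\in\overline R$, this group is closed under multiplication by~(\ref{e:bracket}). Hence it is all of $\ocal/\afr$. The image of $W$ in $\vcal/\afr\vcal$ therefore contains
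\[
\sum_{\beta,j}(\ocal/\afr)e_\beta\xi_j=\sum_\beta e_\beta(\vcal/\afr\vcal)=\vcal/\afr\vcal.
\]
Thus $W+f(z)\vcal=\vcal$. Since $z\in R(\Theta)$, the quotient $\vcal/W$ is an $\bbf_p[z]$-module. It is finitely generated by~(\ref{e:fg}), and $f(z)$ acts on it surjectively. Hence it is a torsion module, and so it is finite.
\end{proof}

\subsection{The higher layers.}\label{ss:higher}
In characteristic $p$, a subgroup of finite index in $\bbu(\ocal)$ need not contain any $\bbu(J)$. So we have to keep track of congruence levels as we descend.

\begin{proof}[Proof of Theorem~\ref{t:parabolic}]
Let $\Delta\subseteq\bbp(J_0)$ be generated by $\Theta$ and the $u_j$. It has at most $n^2+3+3n+n\le2n^2$ generators, since $n\ge8$. For a nonzero ideal $J$, put $\Delta_i(J)=\Delta\cap\bbu_i(J)$. We claim that
\begin{equation}\label{e:layers}
\pi_i(\Delta_i(J))\text{ contains an $\ocal$-lattice in $V_i$, for all $i\ge1$ and all $J\ne0$.}
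\end{equation}
The group $\pi_1(\Delta\cap\bbu(k))$ lies between $W$ and $\vcal$. The subgroup $\Delta_1(J)$ has finite index in $\Delta\cap\bbu(k)$ and is normalized by $\Theta$. So $\pi_1(\Delta_1(J))$ is an $R(\Theta)$-submodule of finite index in $\vcal$, and (\ref{e:lattice}) proves the claim for $i=1$.

Commutators of $\Delta_1(J)$ with $\Delta_i(J)$ lie in $\Delta_{i+1}(J)$. The brackets of an $\ocal$-lattice in $V_1$ with an $\ocal$-lattice in $V_i$ generate, as an additive group, an $\ocal$-lattice in $V_{i+1}$. So (\ref{e:layers}) follows by induction on $i$.

We now show by descending induction that $\Delta\supseteq\bbu_i(J_i)$ for some $J_i\ne0$. For large $i$ the group $\bbu_i$ is trivial. Suppose that $J_{i+1}$ has been found. By~(\ref{e:layers}), we can choose a nonzero $J_i\subseteq J_{i+1}$ with
\[
\pi_i(\bbu_i(J_i))\subseteq\pi_i(\Delta_i(J_{i+1})).
\]
Given $u\in\bbu_i(J_i)$, take $u'\in\Delta_i(J_{i+1})$ with the same image. Then $u'^{-1}u$ lies in $\bbu_{i+1}(J_{i+1})\subseteq\Delta$, and so $u\in\Delta$. The case $i=1$ is the theorem.
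\end{proof}

\subsection{Completion of the proofs.}

\begin{proof}[Proof of Theorem~\ref{t:virtual}]
The lattice $\Gamma$ is commensurable with some $\bbg(\ocal)$. By the first part of Theorem~\ref{t:known}, it contains some $\bbg(J_0)$. Fix two opposite minimal parabolic $k$-subgroups, with unipotent radicals $\bbu^\pm$. At most $n$ maximal proper parabolic $k$-subgroups contain one of the two. Apply Theorem~\ref{t:parabolic} to each of them, and let $\Delta\subseteq\Gamma$ be generated by all the resulting groups. Then $d(\Delta)\le2n^3$.

As a $k$-variety, $\bbu^+$ is the product of the relative root groups of the non-divisible positive roots. Each of these root groups lies in the unipotent radical of one of our maximal parabolic subgroups. If $J$ is small enough, the components of any element of $\bbu^+(J)$ lie in prescribed congruence subgroups, and hence in $\Delta$. So $\Delta\supseteq\bbu^+(J)$, and likewise $\Delta\supseteq\bbu^-(J)$. By the second part of Theorem~\ref{t:known}, $\Delta$ has finite index in $\Gamma$.
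\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:profinite}]
The first inequality is clear. Let $\Delta$ be as in Theorem~\ref{t:virtual}, and let $N$ be its normal core in $\Gamma$. The finite group $\Gamma/N$ has $d(\widehat\Gamma)$ generators. Their lifts, together with the generators of $\Delta$, generate $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nonuniform}]
Put $x=\vol(G/\Gamma)$, and let $\Gamma_0$ be a maximal lattice containing $\Gamma$. Take $\Lambda$ as in Theorem~\ref{t:covolume}, and put $\Gamma'=\Gamma\cap\Lambda$. Then
\[
\log[\Gamma:\Gamma']\le\log[\Gamma_0:\Lambda]\ll\log x\qquad\text{and}\qquad[\Lambda:\Gamma']\le[\Gamma_0:\Gamma]\le x.
\]
By strong approximation and the first part of Theorem~\ref{t:known}, the profinite completion of $\Lambda$ is $P$. So the completion of $\Gamma'$ is an open subgroup $H$ of index at most $x$ in $P$. Corollary~\ref{c:profinite}, applied to $\Gamma'$, and Proposition~\ref{p:open} give
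\[
d(\Gamma)\le\log[\Gamma:\Gamma']+d(H)+2n^3\ll\log x.
\]
The group $\Gamma'^{\,\ab}$ is finitely generated, and its profinite completion is the finite group $H^{\ab}$. So the two groups are equal, and
\[
\log|\Gamma^{\ab}|\le\log[\Gamma:\Gamma']+\log|H^{\ab}|\ll\log x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Outside type A every lattice is non-uniform and non-exceptional, so Theorem~\ref{t:nonuniform} gives the upper bound.

For the lower bound we repeat the standard argument. The group $G$ has a lattice $\Lambda=\bbg(k)\cap\prod_{w\ne v}P_w$; see~\cite[Section 4.9]{SG}. Fix it, together with a place $w$ at which $P_w$ is hyperspecial. The subgroup $\Lambda\cap P_w^{(i)}$ has index at most $q_w^{2ni}$ in $\Lambda$. By strong approximation it maps onto $P_w^{(i)}/P_w^{(2i)}$, which is an elementary abelian $p$-group of order $q_w^{ni}$. So it needs at least $ni$ generators. Taking the largest $i$ with $q_w^{2ni}\,\vol(G/\Lambda)\le x$ gives $d_x(G)\ge C_1\log x$ for all large $x$.
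\end{proof}

\subsection{Appendix: table of notations.}
\[
\begin{array}{l|l}
d(\bullet)&\mbox{Least number of (topological) generators}\\
n&\dim\bbg_0\\
k,\ v,\ \ocal&\mbox{A function field, a place with $k_v=K$, the functions regular off $v$}\\
\|T\|&\prod_{w\in T}q_w\\
\mathbb H(J)&\mbox{The principal congruence subgroup of level $J$}\\
P_w,\ P&\mbox{The parahoric subgroups that define $\Lambda$, and their product}\\
T_0&\mbox{The places at which $P_w$ is not hyperspecial}\\
S_w&\mbox{The simple quotient of a hyperspecial $P_w$}\\
\bbp=\bbm\bbu&\mbox{A maximal proper parabolic $k$-subgroup}\\
\bbl,\ \Gamma_L&\mbox{The $K$-isotropic part of $\bbm'$, and $\bbl(J_0)$}\\
V_i,\ \pi_i&\mbox{The layers of $\bbu$ and the maps onto them}\\
\vcal&\mbox{The $\ocal$-span of $\pi_1(\bbu(J_0))$ in $V=V_1$}\\
A,\ F,\ \chi&\mbox{The $k$-span of $\Gamma_L$ in $\End(V)$, its center, its reduced trace}\\
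R(\Theta)&\mbox{The $\bbf_p$-span of $\Theta$ in $\End(V)$}
\end{array}
\]

\end{document}
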